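\documentclass[12pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\m}{\mathsf m}
\newcommand{\M}{\mathsf M}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Impenetrable bosons in a general trap, unitary random matrix ensembles, and a Painlev\'e XXXIV edge profile}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the large $N$ behavior of the one-body density matrix of $N$ impenetrable bosons on the line, for any smooth trap in which the gas fills one interval with regular endpoints. The limit is the kernel that Brun and Dubail predicted from conformal field theory. The convergence holds in operator norm, so each occupation number is asymptotic to a positive constant times $\sqrt N$. At the boundary of the gas the density matrix has a universal profile, given by the Painlev\'e XXXIV transcendent of Its, Kuijlaars and \"Ostensson with $\alpha=1/2$. The main step is to show that, after a change of variable, the ground state is within $O(1/N)$ of the square root of the eigenvalue density of a unitary ensemble. The density matrix then becomes the partition function of an ensemble with two root singularities.
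\end{abstract}

\noindent{\em 2020 Mathematics Subject Classification}: 60B20, 82B10, 81Q20, 33E17

\section{Introduction and statement of results}

\subsection{Impenetrable bosons in a trap}

Let $V\in C^\infty(\R)$ tend to $+\infty$ at $\pm\infty$ and grow at most polynomially. The Tonks-Girardeau gas in the trap $V$ consists of $N$ bosons with Hamiltonian
\begin{equation}
H_N=\sum_{j=1}^N\left(-\frac1{N^2}\frac{\partial^2}{\partial x_j^2}+V(x_j)\right),
\end{equation}
whose wave functions vanish when two particles meet. For $V(x)=x^{2k}$ the factor $N^{-2}$ is only a choice of units. By \cite{Gi} the ground state is $|\Phi_N|$, where $\Phi_N$ is the normalized Slater determinant of the first $N$ one-particle eigenfunctions. The one-body density matrix is
\begin{equation}\label{gammadef}
\gamma_N(x,y)=N\int_{\R^{N-1}}|\Phi_N(x,\mathbf x)|\,|\Phi_N(y,\mathbf x)|\,d\mathbf x .
\end{equation}
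It is the kernel of a positive operator of trace $N$. Its eigenvalues $e_1(\gamma_N)\ge e_2(\gamma_N)\ge\cdots$ are the occupation numbers, and the size of $e_1(\gamma_N)$ measures how close the gas is to Bose-Einstein condensation.

On a ring without a trap, $\gamma_N$ is a Toeplitz determinant. Lenard \cite{Le} showed there that $e_1=O(\sqrt N)$, using an inequality of Szeg\H o. The pointwise asymptotics follow from \cite{Wi}, and Dyson's prediction for $\lim e_1/\sqrt N$ was proved by Claeys and Krasovsky \cite{CK}. In the harmonic trap, $\gamma_N$ is a Hankel determinant. Its asymptotics and the $\sqrt N$ law were predicted in \cite{FFGW,Pa}. The pointwise formula was proved by Krasovsky \cite{Kr}, and merging points in the bulk were treated in \cite{CF}.

For a general trap, $\gamma_N$ is neither a Toeplitz nor a Hankel determinant. The $\sqrt N$ law was observed numerically in lattice models \cite{RM}, and Brun and Dubail \cite{BD} derived a formula for $\gamma_N$ from an assumption of conformal invariance. To our knowledge neither statement has been proved beyond the exactly solvable traps. We prove both.

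Define the Fermi energy $\mu$ and the limiting density $\rho$ by
\[
p(x)=(\mu-V(x))_+^{1/2},\qquad \rho=p/\pi,\qquad \int_\R\rho(x)\,dx=1 .
\]
We call the trap {\em regular} if there is an interval $[a,b]$ such that
\begin{itemize}
\item $V<\mu$ on $(a,b)$ and $V>\mu$ outside $[a,b]$,
\item $V'(a)<0<V'(b)$.
\end{itemize}
No convexity or analyticity is required. The angle variable of the classical motion at energy $\mu$ is
\begin{equation}
\theta(x)=\frac\pi T\int_a^x\frac{dx'}{p(x')},\qquad T=\int_a^b\frac{dx'}{p(x')}.
\end{equation}
With $G$ the Barnes function, the kernel of \cite{BD} is
\begin{equation}\label{Gamma}
\Gamma(x,y)=\frac{G(3/2)^4}{\sqrt{2\pi T}}\,
\frac{(\sin\theta(x)\,\sin\theta(y))^{1/4}}{|\cos\theta(x)-\cos\theta(y)|^{1/2}},
\qquad x,y\in(a,b).
\end{equation}
We extend it by zero to $\R^2$.

\begin{theorem}\label{theorem1}
Let $V$ be a regular trap. Then
\[
\lim_{N\to\infty}N^{-1/2}\gamma_N(x,y)=\Gamma(x,y),
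\]
uniformly on compact subsets of $\{(x,y)\in(a,b)^2: x\neq y\}$. Moreover, there is a constant $C$ such that $\gamma_N(x,y)\le C\sqrt N\,|x-y|^{-1/2}$ for all $N$ and all $x,y\in[a,b]$.
\end{theorem}

\begin{theorem}\label{theorem2}
Let $V$ be a regular trap. Then $N^{-1/2}\gamma_N\to\Gamma$ in operator norm on $L^2(\R)$. The operator $\Gamma$ is compact, and for every $j\geq 1$,
\[
\lim_{N\to\infty}\frac{e_j(\gamma_N)}{\sqrt N}=e_j(\Gamma)>0 .
\]
\end{theorem}

Theorem \ref{theorem2} needs control of $\gamma_N$ when $x$ and $y$ approach each other and an endpoint at the same time. We are not aware of an earlier proof even for the harmonic trap.

\subsection{Reduction to a unitary ensemble}

By a unitary ensemble with weight $w$ we mean the probability measure on $\R^n$ with density proportional to $\Delta(\lambda)^2\prod_jw(\lambda_j)$, where $\Delta(\lambda)=\prod_{i<j}(\lambda_j-\lambda_i)$. For the harmonic trap, $\Phi_N^2$ is of this form. For a general regular trap it is nearly so, in the variable $-\cos\theta$.

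\begin{theorem}\label{theorem3}
Let $V$ be a regular trap. There are a diffeomorphism $\xi$ of $\R$ with $\xi=-\cos\theta$ on $[a,b]$, and a smooth external field $Q$, both independent of $N$, such that the normalized function
\begin{equation}\label{trial}
\widetilde\Phi_N(x_1,\ldots,x_N)=c_N\prod_{i<j}(\xi(x_j)-\xi(x_i))\prod_{j=1}^N\xi'(x_j)^{1/2}e^{-NQ(\xi(x_j))/2}
\end{equation}
satisfies $\|\Phi_N-\widetilde\Phi_N\|_{L^2(\R^N)}=O(1/N)$, for a suitable sign of $c_N$.
\end{theorem}

The closest earlier results that we know are those of Deleporte and Lambert \cite{DL1,DL2}. They prove that the points with density $\Phi_N^2$ have sine and Airy local limits, and that their smooth linear statistics satisfy a central limit theorem. The variable $\theta$ is used to compare these points with the Gaussian unitary ensemble in \cite{SLMS}. Limit theorems of this kind do not determine $\gamma_N$, since $\gamma_N(x,y)/\gamma_N(x,x)$ tends to zero. This is why we need the rate in Theorem \ref{theorem3}.

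\subsection{The edge and the Painlev\'e XXXIV equation}

Insert \eqref{trial} into \eqref{gammadef}. The result is the partition function of an ensemble of Hermitian matrices $M$ with two factors $|\det(M-\xi(x))|^{2\alpha}$ and $|\det(M-\xi(y))|^{2\alpha}$, where $\alpha=1/2$. When $x$ reaches the boundary of the gas, one of these singularities meets a soft edge. Its, Kuijlaars and \"Ostensson \cite{IKO} found the local model for such a collision. We recall it for $\alpha=1/2$. Let $\Sigma$ be the union of the rays $\arg\zeta=0,\pm2\pi/3,\pi$, all oriented from left to right, and put
\[
\M=\frac1{\sqrt2}\begin{pmatrix}1&i\\ i&1\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\sigma_+=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]

\paragraph{Riemann-Hilbert (RH) problem for $\Psi(\zeta;s)$}
\begin{enumerate}
\item[(a)] $\Psi$ is a $2\times2$ matrix function, analytic off $\Sigma$.
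\item[(b)] $\Psi_-^{-1}\Psi_+$ equals $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ on the positive axis, $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on the negative axis, and $\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ on the other two rays.
\item[(c)] $\Psi=\big(I+\Psi_1(s)\zeta^{-1}+O(\zeta^{-2})\big)\zeta^{-\sigma_3/4}\M\, e^{-(\frac23\zeta^{3/2}+s\zeta^{1/2})\sigma_3}$ as $\zeta\to\infty$.
\item[(d)] As $\zeta\to0$, $\Psi=O(|\zeta|^{-1/2})$, and its first column is $O(|\zeta|^{1/2})$ in $|\arg\zeta|<2\pi/3$.
\end{enumerate}
It is shown in \cite[\S 2.3]{IKO}, by a vanishing lemma, that this problem has a unique solution for every real $s$. The solution is analytic in $s$, and (c) is uniform for bounded real $s$. Set
\begin{equation}\label{hdef}
h(s)=-\frac{s^2}4-i\,(\Psi_1(s))_{12}.
\end{equation}
By \cite[\S 1.3]{IKO}, $u=h'$ has no real poles and solves the Painlev\'e XXXIV equation
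\[
u''=4u^2+2su+\frac{(u')^2-1}{2u}.
\]

\begin{theorem}\label{theorem4}
Let $V$ be a regular trap and let $y\in(a,b)$. Then $N^{-5/12}\gamma_N(b,y)$ stays between two positive constants as $N\to\infty$, and
\[
\lim_{N\to\infty}\frac{\gamma_N\big(b+s\,V'(b)^{-1/3}N^{-2/3},\,y\big)}{\gamma_N(b,y)}
=\exp\left(-\int_0^sh(s')\,ds'\right),
\]
uniformly for $s$ in compact subsets of $\R$.
\end{theorem}

\subsection{Overview of the rest of the paper}

Section \ref{section2} contains the proof of Theorem \ref{theorem3}. We write $\widetilde\Phi_N^2$ as the Gaussian unitary ensemble tilted by a quadratic functional. This change of variables is due to Shcherbina \cite{Sh}; see also \cite{BFG}. We then show that $\widetilde\Phi_N$ is an eigenfunction of $H_N$ up to $O(N^{-2})$, by a computation in the spirit of collective field theory \cite{JS}. The spectral gap is at least of order $1/N$, and a deformation to the harmonic trap shows that the nearby eigenfunction is the ground state.

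Section \ref{section3} contains the proofs of the other three theorems. They reduce to the Gaussian ensemble with two root singularities. For two separated points in the bulk we quote known asymptotics. For a point at the edge we use the parametrix of \cite{IKO}. The bound that is uniform in both points comes from a loop equation, which is studied in Subsection \ref{loopsection}. Section \ref{section4} discusses special cases and the limits of the results.

Throughout, $C$ and $c$ are positive constants that do not depend on $N$, on $n$, or on the deformation parameter $t$.

\section{Proof of Theorem \ref{theorem3}}\label{section2}

\subsection{Changes of variables}

All four theorems are covariant under affine changes of $x$, with the corresponding rescaling of $V$, and under adding a constant to $V$. So we assume that $[a,b]=[-1,1]$ and $\mu=0$.

The trap $V_0(x)=4(x^2-1)$ has density $\rho_0(x)=\frac2\pi\sqrt{1-x^2}$, and its Slater determinant is a multiple of $\Delta(x)\prod_je^{-Nx_j^2}$. For $t\in[0,1]$ let $V_t$ be the positive multiple of $(1-t)V_0+tV$ with $\int_{-1}^1\sqrt{-V_t}=\pi$. Each $V_t$ is a regular trap with interval $[-1,1]$ and Fermi energy $0$, and $V_1=V$. Quantities attached to $V_t$ carry an index $t$.

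On $[-1,1]$ define $\xi_t$ and $\Lambda_t$ by
\[
\xi_t=-\cos\theta_t,\qquad \int_{-1}^{\Lambda_t(x)}\rho_0=\int_{-1}^x\rho_t .
\]
Then
\begin{equation}\label{derivs}
\rho_t\,\xi_t'=\frac{1}{T_t}\sqrt{1-\xi_t^2},\qquad 2\Lambda_t'\sqrt{1-\Lambda_t^2}=p_t .
\end{equation}
Both maps are smooth in $(t,x)$ up to $x=\pm1$, with positive $x$-derivative. Indeed, near $x=1$ each of $(\pi-\theta_t(x))^2$ and $(\int_x^1\rho_t)^{2/3}$ is $1-x$ times a smooth positive function, and similarly near $-1$. We extend $\xi_t$ and $\Lambda_t$, smoothly in $(t,x)$, to diffeomorphisms of $\R$ that equal the identity for $|x|\ge2$ and for $t=0$. Put
\[
\kappa_t=\xi_t\circ\Lambda_t^{-1},\qquad
L_t(\lambda,\lambda')=\log\frac{\kappa_t(\lambda)-\kappa_t(\lambda')}{\lambda-\lambda'},\qquad
\LL_t(\nu)=\iint L_t\,d\nu\,d\nu .
\]

We identify $\R\cup\{\infty\}$ with the unit circle through $\chi(\lambda)=(\lambda-i)/(\lambda+i)$. Sobolev norms and trigonometric polynomials refer to this identification. For a signed measure $\nu$ of total mass zero we write $\nu(g)=\int g\,d\nu$ and use the $H^{-3}$ norm
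\[
\|\nu\|^2=\sum_{k\neq0}k^{-6}|\nu(\chi^k)|^2 .
\]
Smooth kernels define bounded multilinear forms for this norm. The maps $\kappa_t$ form a smooth family of diffeomorphisms of the circle, and $L_t$ is smooth on the torus. In particular $\LL_0=0$ and
\begin{equation}\label{Lip}
|\LL_t(\nu)-\LL_{t'}(\nu)|\le C_1|t-t'|\,\|\nu\|^2 .
\end{equation}

\subsection{Some preliminaries on unitary ensembles}

We write $\m=\sum_j\delta_{\lambda_j}$. All weights are assumed to have finite moments. The first lemma does not depend on the weight. Finite rank arguments of this type are familiar for orthogonal polynomial ensembles, see e.g.\ \cite{BrD}.

\begin{lemma}\label{concentration}
\begin{enumerate}
\item[\rm (a)] In every unitary ensemble, $\E|\m(\chi^k)-\E\m(\chi^k)|^2\le|k|$. The variance of $\sum_j(z-\lambda_j)^{-1}$ is at most $(2\,\Im z)^{-2}$.
\item[\rm (b)] There is $c_*>0$ such that $\E\exp(c_*\|\m-\E\m\|^2)\le2$ whenever the points $\kappa_t(\lambda_j)$ form a unitary ensemble for some $t\in[0,1]$.
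\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Pi$ be the orthogonal projection onto the functions $P\sqrt w$ with $P$ a polynomial of degree less than $n$. The ensemble is determinantal with kernel $\Pi$, so the variance of $\m(g)$ is the squared Hilbert-Schmidt norm of $(1-\Pi)g\Pi$. Let $g=\chi^k$ with $k>0$. This operator is then a contraction, and it annihilates $P\sqrt w$ if $(\lambda+i)^k$ divides $P$. Hence its rank is at most $k$, which gives the first bound. Negative $k$ follow by conjugation. The second bound is the case $|k|=1$ after a real affine change of $\lambda$.

(b) By (a), the variance of $\m(g)$ is at most $C\|g\circ\kappa_t^{-1}\|_{H^2}^2\le C\|g\|^2_{H^2}$. For real $g$ and $\tau$, tilting by $e^{\tau \m(g)}$ only changes the weight. So the same bound holds for the second derivative of $\tau\mapsto\log\E e^{\tau\m(g)}$ on all of $\R$. Thus the real and imaginary parts of $X_k=k^{-2}(\m-\E\m)(\chi^k)$ are sub-Gaussian, uniformly in $k$. Since $\|\m-\E\m\|^2=\sum k^{-2}|X_k|^2$, the claim follows from convexity of the exponential.
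\end{proof}

\begin{lemma}\label{tilting}
Let $\PP$ be a unitary ensemble of $n$ points. Let $\nu=\m-\sigma$, where $\sigma$ is a deterministic finite signed measure of mass $n$, and suppose that $\|\E\nu\|\le B$. Let $\PP^t$ be the probability measure proportional to $e^{\LL_t(\nu)}\PP$.
\begin{enumerate}
\item[\rm (a)] For all $t\in[0,1]$ and all events $\mathcal A$,
\[
c\le\E e^{\LL_t(\nu)}\le C,\qquad \E^te^{c\|\nu\|^2}\le C,\qquad \PP^t(\mathcal A)\le C\,\PP(\mathcal A)^c,
\]
with constants that depend only on $B$ and on the family $\kappa_t$.
\item[\rm (b)] Consider a sequence of such data with a common $B$. If $\nu(g)$ converges in law for every real trigonometric polynomial $g$, then $\E e^{\LL_1(\nu)}$ has a positive limit, which depends only on the limit laws.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Up to one-body factors, $e^{\LL_t(\nu)}$ equals $\Delta(\kappa_t(\lambda))^2/\Delta(\lambda)^2$. So Lemma \ref{concentration}(b) applies to every $\PP^t$. Suppose that $\|\E^{t'}\nu\|\le B'$. Then
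\[
\E^{t'}\exp(\tfrac12c_*\|\nu\|^2)\le2e^{c_*B'^2}.
\]
If $|t-t'|\le c_*/(4C_1)$, it follows from \eqref{Lip} that $e^{\pm(\LL_t-\LL_{t'})}$ are bounded in $L^2(\PP^{t'})$. Hence $\E^{t'}e^{\LL_t-\LL_{t'}}$ lies between two positive constants, and $d\PP^t/d\PP^{t'}$ is bounded in $L^2(\PP^{t'})$. By the Cauchy-Schwarz inequality, $\PP^t(\mathcal A)\le C\PP^{t'}(\mathcal A)^{1/2}$ and $\|\E^t\nu\|\le B''$, where $C$ and $B''$ depend only on $B'$. The step length does not depend on $B'$. So a fixed number of steps, starting from $t'=0$, covers $[0,1]$.

(b) The Fourier coefficients of $\nu$ converge jointly in law, and $\|\nu\|$ is bounded in probability. Truncating the Fourier series of $L_1$ shows that $\LL_1(\nu)$ converges in law. By (a) we have $\E[e^{\LL_1(\nu)};\mathcal A]\le C\PP(\mathcal A)^c$, so $e^{\LL_1(\nu)}$ is uniformly integrable.
\end{proof}

\subsection{The Gaussian ensemble with two singularities off the real line}\label{loopsection}

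Let $\PP_G$ be the ensemble of $n$ points with weight $e^{-2n\lambda^2}$, and let $\PP_{z_1,z_2}$ be the one with weight $|\lambda-z_1||\lambda-z_2|e^{-2n\lambda^2}$. With $x_l=\Re z_l$, we put
\begin{equation}\label{Zdef}
Z_n(z_1,z_2)=(4e)^ne^{-n(x_1^2+x_2^2)}\,\E_G\prod_{j=1}^n|\lambda_j-z_1||\lambda_j-z_2|,
\qquad \nu_n=\m-n\rho_0 .
\end{equation}
Clearly $Z_n(x_1,x_2)\le Z_n(z_1,z_2)$. Moving the singularities off the line in this way is the analogue of Szeg\H o's device in \cite{Le}.

Let $R(z)=(z^2-1)^{1/2}$, cut along $[-1,1]$ and with $R(z)\sim z$ at infinity. The function $J=z-R$ maps $\mathbb C\setminus[-1,1]$ into the unit disc, and $J'=-J/R$. The potential $U(z)=\int\log(z-\lambda)\rho_0(\lambda)\,d\lambda$ satisfies $U'=2J$ and
\begin{equation}\label{U}
U(z)=z^2-\tfrac12\log(4e)-\varphi(z),\qquad \varphi(z)=2\int_1^zR .
\end{equation}

\begin{proposition}\label{loop}
Let $K>0$ and let $K_0$ be sufficiently large. For $|x_1|,|x_2|\le1+Kn^{-2/3}$, define $z_l=x_l+i\eta_l$ by $n\eta_l|R(z_l)|=4K_0$. Then the following hold for large $n$, uniformly in $x_1,x_2$.
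\begin{enumerate}
\item[\rm (a)] Under both $\PP_G$ and $\PP_{z_1,z_2}$,
\[
\left|\E\int\frac{d\nu_n(\lambda)}{z-\lambda}\right|\le\frac C{\Im z}\quad\text{for }\Im z>0,\qquad \|\E\nu_n\|\le C .
\]
\item[\rm (b)] $c\,(\eta_1\eta_2)^{-1/4}\le Z_n(z_1,z_2)\le C\,(\eta_1\eta_2)^{-1/4}|z_1-\bar z_2|^{-1/2}$.
\end{enumerate}
\end{proposition}

Since $|R|$ increases along vertical rays, $\eta_l$ is well defined. We always have $c/n\le\eta_l=o(1)$. In the bulk $\eta_l$ is of order $1/n$, and at the edges it is of order $n^{-2/3}$. For $K_0$ large we also have
\begin{equation}\label{angle}
|x_l|\le1+\eta_l .
\end{equation}

\begin{proof}
For $\tau\in[0,1]$ let $\E_\tau$ refer to the weight $(|\lambda-z_1||\lambda-z_2|)^\tau e^{-2n\lambda^2}$. Write $\eta=\Im z$ and
\[
W(z)=\E_\tau\sum_j\frac1{z-\lambda_j}=2nJ(z)+w(z).
\]

{\bf Step 1: The loop equation.}
Integration by parts, as in \cite{Jo}, gives
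\[
W^2+v-4n(zW-n)+\frac\tau2\sum_\zeta\frac{W(z)-W(\zeta)}{z-\zeta}=0 .
\]
Here $\zeta$ runs over $z_1,\bar z_1,z_2,\bar z_2$, and $v(z)$ is the centered second moment of $\sum_j(z-\lambda_j)^{-1}$. By Lemma \ref{concentration}(a), $|v|\le\eta^{-2}$. Using $z=(J+1/J)/2$, we rewrite the equation as
\begin{equation}\label{loop1}
w=\tau w_1+\frac1{4nR}\Big(w^2+v+\frac\tau2\sum_\zeta\frac{w(z)-w(\zeta)}{z-\zeta}\Big),
\end{equation}
where
\[
w_1(z)=-\frac12\frac d{dz}\sum_\zeta\log(1-J(z)J(\zeta)).
\]
The Schwarz-Pick lemma gives $|w_1|\le4|J'|/(1-|J|^2)\le2/\eta$.

Let $\Omega=\{z:\eta>0,\ n\eta|R(z)|\ge K_0\}$ and $B=B(\tau)=\sup_\Omega\eta|w|$. The discs $|z-z_l|\le\eta_l/2$ lie in $\Omega$. For $z\in\Omega$ we claim that
\[
\sum_{\zeta=z_l,\bar z_l}\frac{w(z)-w(\zeta)}{z-\zeta}=-\frac{2\,\Re w(z_l)}{z-\bar z_l}+O(B\eta^{-2}).
\]
If $|z-z_l|\le\eta_l/4$, then every term is $O(B\eta^{-2})$ by Cauchy's estimate. Otherwise $|z-z_l|\ge\eta/5$, and the claim follows from $w(\bar z_l)=\overline{w(z_l)}$ and $|(z_l-\bar z_l)w(z_l)|\le2B$. Thus on $\Omega$, with an absolute implied constant,
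\begin{equation}\label{loop2}
w(z)=\tau w_1(z)+\sum_{l=1}^2\frac{d_l}{R(z)(z-\bar z_l)}+O\Big(\frac{1+B^2}{n|R(z)|\eta^2}\Big).
\end{equation}
The numbers $d_l=-\tau\,\Re w(z_l)/(4n)$ are {\em real}, and $|d_l|\le B|R(z_l)|/K_0$.

{\bf Step 2: Proof of (a).}
From $|\bar z_l\pm1|\le|z\pm1|+|z-\bar z_l|$ we get $|R(z_l)|\le2|R(z)||z-\bar z_l|/\eta$. Hence \eqref{loop2} implies
\[
B\le2+C(1+B^2)/K_0
\]
with $C$ absolute. For large $K_0$ this excludes the value $B=3$.

At $\tau=0$, equation \eqref{loop1} gives $\eta|w|\le(1+\eta^2|w|^2)/(4K_0)$ on $\Omega$. Since $\eta w\to0$ along vertical rays, it follows that $B(0)\le1$. The function $B(\tau)$ is continuous, because the ensembles vary continuously in total variation and $\eta|\sum_j(z-\lambda_j)^{-1}|\le n$. So $B(\tau)<3$ on $[0,1]$.

Now let $z\notin\Omega$, and let $z'\in\partial\Omega$ lie vertically above $z$, with $\eta'=\Im z'$. For real $\lambda$,
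\[
\left|\frac1{z-\lambda}-\frac1{z'-\lambda}\right|\le\frac{\eta'}{\eta}\left|\Im\frac1{z'-\lambda}\right| .
\]
Since $|\Im J|\le|R|$, both $\eta'n|\Im J(z')|$ and $\eta'|\Im W(z')|$ are bounded. Hence $|w(z)|\le C/\eta$ in the whole upper half-plane. Finally,
\[
w(z)=-\chi'(z)\sum_{k\ge1}\E_\tau\nu_n(\chi^{-k})\,\chi(z)^{k-1},\qquad 2\eta|\chi'(z)|=1-|\chi(z)|^2 .
\]
Cauchy's estimate gives $|\E_\tau\nu_n(\chi^k)|\le C|k|$, and (a) follows.

{\bf Step 3: Proof of (b).}
Let $X_k=\int\log|z_k-\lambda|\,d\nu_n(\lambda)$ for $k=1,2$. Then
\[
\E_\tau X_k=-\Re\int_{z_k}^{z_k+i\infty}w(z)\,dz .
\]
The error term in \eqref{loop2} contributes $O(1)$ to this integral. To treat the terms with $d_l$, consider
\[
u_l(z)=\Re\int_z^\infty\frac{dz'}{R(z')(z'-\bar z_l)} .
\]
This function is harmonic in the upper half-plane, continuous up to the boundary, and zero at infinity. Its total variation on $\R$ is at most
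\[
\int_{-1}^1\frac{\eta_l\,dx}{\sqrt{1-x^2}\,|x-z_l|^2}+\int_{|x|>1}\frac{dx}{\sqrt{x^2-1}\,|x-z_l|}\le\frac C{|R(z_l)|}.
\]
Indeed, the first integral equals $\pi|\Im(1/R(z_l))|$. In the second, \eqref{angle} gives $|x-z_l|\ge c(x-1+|z_l-1|)$ for $x>1$, and similarly for $x<-1$. By the maximum principle $d_lu_l=O(1)$. Writing $J_k=J(z_k)$, we obtain
\[
\E_\tau X_k=-\frac\tau2\sum_\zeta\log|1-J_kJ(\zeta)|+O(1).
\]

Since $\Re\varphi=0$ on $[-1,1]$, we have $n\,\Re\varphi(z_l)=O(n\eta_l|R(z_l)|)=O(1)$. Also $n\eta_l^2=O(1)$. So by \eqref{U},
\[
\log Z_n(z_1,z_2)=\log\E_Ge^{X_1+X_2}+O(1)=\int_0^1\E_\tau(X_1+X_2)\,d\tau+O(1).
\]
Therefore $Z_n(z_1,z_2)$ is comparable to
\[
\big|(1-J_1J_2)(1-J_1\bar J_2)\big|^{-1/2}\prod_{l=1}^2\big((1-|J_l|^2)\,|1-J_l^2|\big)^{-1/4}.
\]
We have $(1-|J_l|^2)|1-J_l^2|=2|J_l|(1+|J_l|^2)\,\eta_l\,|R(z_l)|/\Im R(z_l)$. By \eqref{angle} this is comparable to $\eta_l$. Moreover,
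\[
4\ge|(1-J_1J_2)(1-J_1\bar J_2)|\ge|J_1-\bar J_2|\,|1-J_1\bar J_2|=2|J_1J_2|\,|z_1-\bar z_2| .
\]
This proves (b).
\end{proof}

\subsection{The approximate ground state}

In this subsection $n=N$. With $\lambda_j=\Lambda_t(x_j)$ we define
\begin{equation}\label{trial2}
\widetilde\Phi_{N,t}(x_1,\ldots,x_N)=\Phi_{N,0}(\lambda_1,\ldots,\lambda_N)\,
\frac{e^{\LL_t(\nu_N)/2}}{(\E_Ge^{\LL_t(\nu_N)})^{1/2}}\prod_{j=1}^N\Lambda_t'(x_j)^{1/2}.
\end{equation}
This is a normalized antisymmetric Schwartz function. Under $\widetilde\Phi_{N,t}^2$, the $\lambda_j$ have the law $\PP_G^t$ of Lemma \ref{tilting}. That lemma applies because of Proposition \ref{loop}(a).

We suppress the index $t$ for now. Expanding $\LL(\nu_N)$ gives
\begin{equation}\label{trial3}
\widetilde\Phi_N=c_N\,\Delta(x)\exp\Big(\frac12\sum_{i,j}\ell(x_i,x_j)-\frac N2\sum_jq(x_j)\Big),
\end{equation}
where
\[
\ell(x,y)=\log\frac{\xi(x)-\xi(y)}{x-y},\qquad q(x)=2\Lambda(x)^2+2\int L(\Lambda(x),\lambda)\rho_0(\lambda)\,d\lambda .
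\]
For $t=1$ this is \eqref{trial} with $Q=q\circ\xi^{-1}$. By \eqref{U},
\begin{equation}\label{EL}
2\int\log|\xi(x)-\xi(y)|\,\rho(y)\,dy-q(x)\quad\text{is constant on }[-1,1].
\end{equation}

\begin{lemma}\label{quasimode}
There are real numbers $\widetilde E=\widetilde E_{N,t}$ such that $\|(H_{N,t}-\widetilde E)\widetilde\Phi_{N,t}\|\le CN^{-2}$.
\end{lemma}

\begin{proof}
For a compactly supported signed measure $\sigma$ put
\begin{align*}
A_\sigma(x)&=\int\ell_x(x,y)\,d\sigma(y)-\tfrac12q'(x),\\
\mathcal E(\sigma)&=\int V\,d\sigma-\iint\frac{A_\sigma(x)-A_\sigma(y)}{x-y}\,d\sigma(x)\,d\sigma(y)-\int A_\sigma^2\,d\sigma .
\end{align*}
Take $\sigma=\frac1N\sum_j\delta_{x_j}=\rho+\nu/N$. The exponent in \eqref{trial3} has first $x_j$-derivative $NA_\sigma(x_j)$ and second $x_j$-derivative $NA_\sigma'(x_j)+\ell_{xy}(x_j,x_j)$. Since $\Delta(x)$ is a harmonic function, we find
\begin{equation}\label{local}
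\frac{H_N\widetilde\Phi_N}{\widetilde\Phi_N}=N\mathcal E(\sigma)-\frac1{N^2}\sum_j\ell_{xy}(x_j,x_j).
\end{equation}
The functional $\mathcal E$ is a cubic polynomial with smooth kernels. So
\begin{equation}\label{Taylor}
N\mathcal E(\rho+\nu/N)=N\mathcal E(\rho)+\nu(F_1)+N^{-1}\nu^{\otimes2}(F_2)+N^{-2}\nu^{\otimes3}(F_3),
\end{equation}
with symmetric functions $F_k$ that are smooth in all variables, including $t$. As $\nu$ has mass zero, we may arrange that $F_1(0)=0$ and $F_2(0,\cdot)=F_2(\cdot,0)=0$.

We claim that $F_1=0$ on $[-1,1]$ and $F_2=0$ on $[-1,1]^2$. Let $f\in C_c^\infty(-1,1)$ with $\int f=0$, and now take $\sigma=\rho+\varepsilon f$. Write $\mathcal H\sigma(x)={\rm p.v.}\int\sigma(y)(x-y)^{-1}dy$. The double integral in $\mathcal E(\sigma)$ equals $2\int A_\sigma(\mathcal H\sigma)\sigma$. By the classical identity $\int(\mathcal H\sigma)^2\sigma=\frac{\pi^2}3\int\sigma^3$,
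\[
\mathcal E(\sigma)=\int V\sigma+\frac{\pi^2}3\int\sigma^3-\int(A_\sigma+\mathcal H\sigma)^2\sigma .
\]
Define $\tilde f$ by $f=(\tilde f\circ\xi)\,\xi'$. By \eqref{EL}, on $(-1,1)$ we have $A_\sigma+\mathcal H\sigma=\varepsilon\,\xi'\cdot(\mathcal H\tilde f)\circ\xi$. So the coefficient of $\varepsilon$ in $\mathcal E(\sigma)$ is $\int(V+\pi^2\rho^2)f=0$. By the first identity in \eqref{derivs}, the coefficient of $\varepsilon^2$ is
\begin{equation}\label{second}
\frac1T\int_{-1}^1\big(\pi^2\tilde f(\xi)^2-(\mathcal H\tilde f)(\xi)^2\big)\sqrt{1-\xi^2}\,d\xi .
\end{equation}
Put $\xi=\cos\vartheta$. Since $\int\tilde f=0$, we can expand $\tilde f\sin\vartheta=\sum_{k\ge1}f_k\cos k\vartheta$, and then $(\mathcal H\tilde f)\sin\vartheta=-\pi\sum_{k\ge1}f_k\sin k\vartheta$. So \eqref{second} vanishes by Parseval's identity. This cancellation is the reason for the choice $\xi=-\cos\theta$. It follows that $F_1'=0$ on $[-1,1]$ and, by polarization, that $\partial_x\partial_yF_2=0$ on $[-1,1]^2$. This proves the claim.

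Consider the event that $|\lambda_j|\le1+N^{-1/4}$ for all $j$. All derivatives of $F_1$ and $F_2$ vanish on $[-1,1]$ and $[-1,1]^2$, and $\nu$ has total variation at most $2N$. So on this event the terms with $F_1$ and $F_2$ in \eqref{Taylor} are $O(N^{-2})$. We may also cut off $F_3$ and $\ell_{xy}$ smoothly outside a fixed compact set. Since $\nu_N$ is the image of $\nu$ under $\Lambda$, the right-hand side of \eqref{local} equals
\[
\widetilde E+O\big(N^{-2}(1+\|\nu_N\|^3)\big),\qquad
\widetilde E=N\mathcal E(\rho)-\frac1N\int\ell_{xy}(x,x)\rho(x)\,dx .
\]
By Lemma \ref{tilting}(a), the error is $O(N^{-2})$ in $L^2(\PP_G^t)$.

Off this event, \eqref{local} is bounded by $CN(1+\max_j|\lambda_j|)^C$. We have $\PP_G(\max_j|\lambda_j|>1+r)\le2Ne^{-2Nr^2}$ for $r>0$, see \cite{HT}. By the last bound in Lemma \ref{tilting}(a), the complement of the event contributes less than any power of $1/N$.
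\end{proof}

\subsection{Completion of the proof of Theorem \ref{theorem3}}

Let $E_1<E_2<\cdots$ be the eigenvalues of $H^{(1)}=-N^{-2}\partial_x^2+V_t$. The next lemma is a weak form of the Bohr-Sommerfeld rule. We include a proof because we need uniformity in $t$.

\begin{lemma}\label{gap}
Uniformly in $t$, we have $E_N,E_{N+1}\to0$, and $E_{N+1}-E_N\ge c/N$ for large $N$.
\end{lemma}

\begin{proof}
The first statement is Weyl's law, which is uniform in $t$ by Dirichlet-Neumann bracketing. Suppose that $N(E_{N+1}-E_N)\to0$ along a sequence on which $t\to t_*$. On $I=[-\frac12,\frac12]$ let
\[
k(x)=(E_N-V_t(x))^{1/2},\qquad v=k^{-1/2}\exp\Big(iN\int_0^xk\Big).
\]
Then $(H^{(1)}-E_N)v=O(N^{-2})$ on $I$. In the span of the two eigenfunctions choose a unit vector $\phi$ whose Wronskian with $v$ vanishes at $0$. Since $\|(H^{(1)}-E_N)\phi\|=o(1/N)$, the derivative of $N^{-1}(\phi'v-\phi v')$ tends to zero in $L^1(I)$. Hence $N^{-1}\phi'-ik\phi\to0$ in $L^2(I)$. So a semiclassical measure of the sequence $\phi$ gives no mass to negative momenta over the interior of $I$.

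On the other hand, $\phi$ is an $o(1/N)$ quasimode in a uniformly confining potential. Its semiclassical measures are therefore probability measures on the zero energy curve of $V_{t_*}$, invariant under the classical flow \cite[\S5.2]{Zw}. That curve is a single periodic orbit, so every arc of it has positive mass. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem3}]
On antisymmetric functions, $H_{N,t}$ has the simple lowest eigenvalue $E=E_1+\cdots+E_N$. By Lemma \ref{gap}, the rest of the spectrum lies above $E+c/N$. Put $P(t)=|\langle\Phi_{N,t},\widetilde\Phi_{N,t}\rangle|^2$. The variance of $H_{N,t}$ in the state $\widetilde\Phi_{N,t}$ is at least $P(1-P)c^2N^{-2}$. By Lemma \ref{quasimode} it is at most $CN^{-4}$. Hence
\[
P(t)(1-P(t))\le CN^{-2},\qquad 0\le t\le1 .
\]

For fixed $N$ the function $P$ is continuous. Indeed, $V_t$ depends continuously on $t$, locally uniformly in $x$, and tends to $+\infty$ uniformly in $t$. So its eigenvalues, which are simple, and its eigenprojections are continuous in $t$. Continuity of $\widetilde\Phi_{N,t}$ is clear from \eqref{trial3}.

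Since $P(0)=1$, we conclude for large $N$ that $P>1/2$ on $[0,1]$. Thus $1-P(1)\le CN^{-2}$, which is the theorem.
\end{proof}

From now on $t=1$ and we drop the index. The exclusion principle turns Theorem \ref{theorem3} into a pointwise bound.

\begin{corollary}\label{pointwise}
The difference $\delta=\widetilde\Phi_N-\Phi_N$ satisfies
\[
\sup_{x\in\R}\,N\int_{\R^{N-1}}|\delta(x,\mathbf x)|^2\,d\mathbf x\le CN^{-1/2}.
\]
\end{corollary}

\begin{proof}
Pairing $(H_N-\widetilde E)\widetilde\Phi_N$ with $\Phi_N$ gives $\widetilde E-E=O(N^{-2})$. Hence $\|(H_N-E)\delta\|=O(N^{-2})$. Since $E\le CN$, $V\ge-C$ and $\|\delta\|\le C/N$, it follows that $\|\nabla\delta\|^2\le CN$.

Split $\delta=\delta_1+\delta_2$, where $\delta_1$ contains the frequencies $|k|\le N^{3/2}$ in the first variable. For antisymmetric $\delta$ and any $f\in L^2(\R)$,
\[
N\Big\|\int f(x')\,\delta(x',\cdot)\,dx'\Big\|^2\le\|f\|^2\|\delta\|^2 .
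\]
Taking $f(x')=\sin(N^{3/2}(x-x'))/(\pi(x-x'))$ gives $N\|\delta_1(x,\cdot)\|^2\le CN^{-1/2}$. By the Cauchy-Schwarz inequality in $k$,
\[
N\|\delta_2(x,\cdot)\|^2\le N^{-3/2}\,N\|\partial_{x_1}\delta\|^2=N^{-3/2}\|\nabla\delta\|^2\le CN^{-1/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{theorem1}, \ref{theorem2} and \ref{theorem4}}\label{section3}

\subsection{Two singularities in the bulk}

Let $d\omega=d\lambda/(\pi\sqrt{1-\lambda^2})$ on $[-1,1]$. In this section $g$ is a real trigonometric polynomial, hence a bounded real analytic function on $\R$. We write
\[
g(\cos\vartheta)=\sum_{k\ge0}g_k\cos k\vartheta,\qquad \sigma^2(g)=\frac14\sum_{k\ge1}kg_k^2 .
\]
Under $\PP_G$, the variable $\nu_n(g)$ converges in law to the normal distribution $\mathcal N(0,\sigma^2(g))$, see \cite{Jo}. We quote the corresponding result with singularities.

\begin{proposition}[\cite{BWW,Ch,Kr}]\label{bulk}
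Let $x=x_n$ and $y=y_n$ converge to two distinct points of $(-1,1)$. Then
\begin{equation}\label{Kras}
Z_n(x,y)=G(3/2)^4\sqrt n\,\frac{((1-x^2)(1-y^2))^{1/8}}{|x-y|^{1/2}}\,(1+o(1)),
\end{equation}
and under $\PP_{x,y}$,
\begin{equation}\label{CLT}
\nu_n(g)+\tfrac12(g(x)+g(y))-\omega(g)\ \longrightarrow\ \mathcal N(0,\sigma^2(g))\quad\text{in law}.
\end{equation}
\end{proposition}

Formula \eqref{Kras} is the main theorem of \cite{Kr} with $\alpha_1=\alpha_2=1/2$. The Laplace transform of \eqref{CLT} is a ratio of Hankel determinants, with and without a factor $e^{\tau g}$ in the weight. Its limit is given by \cite[Theorem 1.1]{Ch}.

\subsection{Steepest descent analysis for a singularity at the edge}

For a single singularity at the edge, Painlev\'e formulas for the partition function appear in \cite{FW,WXZ}. We need to allow a second singularity and a smooth perturbation.

\begin{proposition}\label{edge}
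Let $x=1+s/(2n^{2/3})$ with $s$ bounded, and let $y$ stay in a compact subset of $(-1,1)$. Then \eqref{CLT} holds under $\PP_{x,y}$. Uniformly in $s$ and $y$,
\begin{equation}\label{logder}
\frac{\partial}{\partial s}\log Z_n(x,y)=-h(s)+O(n^{-1/3}).
\end{equation}
If $z_1,z_2$ are attached to $x,y$ as in Proposition \ref{loop}, then $Z_n(x,y)\ge cZ_n(z_1,z_2)$. In particular $Z_n(x,y)$ is of exact order $n^{5/12}$.
\end{proposition}

\begin{proof}
Put $\varpi(z)=(z-x)(z-y)e^{\tau g(z)}$, with $\tau$ real and bounded. Let $Y$ solve the RH problem of \cite{FIK} for the orthogonal polynomial of degree $n$ with weight $|\varpi(\lambda)|e^{-2n\lambda^2}$. For the ensemble with this weight,
\[
W(z)=\E\sum_j\frac1{z-\lambda_j}=(Y^{-1}(z)Y'(z))_{11}.
\]

{\bf Step 1: The parametrices.}
We follow \cite[\S2.5]{IKO}. As there, we keep the equilibrium measure unchanged, and we close the lens at the singularity $x$ instead of at the endpoint $1$. So we open lenses around $[-1,y]$ and $[y,x]$. Outside the lenses the transformed matrix is
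\[
S=(4e)^{n\sigma_3/2}\,Y\,(4e)^{-n\sigma_3/2}e^{-nU\sigma_3}.
\]
Let $D$ be the Szeg\H o function of $[-1,x]$ with $D_+D_-=|\varpi|$. The outer parametrix is
\[
P^{(\infty)}=D(\infty)^{\sigma_3}\M^{-1}\beta^{-\sigma_3}\M D^{-\sigma_3},\qquad \beta(z)=\Big(\frac{z-x}{z+1}\Big)^{1/4}.
\]
In fixed discs around $-1$ and $y$ we use the Airy parametrix \cite{DKMVZ} and the Bessel parametrix \cite{KV}. Both match $P^{(\infty)}$ up to $O(1/n)$.

In a fixed disc around $1$, let $f=(\frac32\varphi)^{2/3}$ and $\hat f=f-f(x)$. Then $f'(1)=2$ and $s_n=n^{2/3}f(x)=s+O(n^{-2/3})$. The factor $(z-y)e^{\tau g(z)}$ is analytic and nonzero in this disc. So the construction of \cite{IKO} gives the parametrix
\[
P^{(1)}=\mathsf E\,n^{\sigma_3/6}\,\Psi(n^{2/3}\hat f;s_n)\,e^{n\varphi\sigma_3}\varpi^{-\sigma_3/2},\qquad
\mathsf E=P^{(\infty)}\varpi^{\sigma_3/2}\M^{-1}\hat f^{\sigma_3/4},
\]
where $\mathsf E$ is analytic and bounded in the disc.

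{\bf Step 2: The first correction.}
With $\zeta=n^{2/3}\hat f$ we have
\[
n\varphi=\tfrac23(\zeta+s_n)^{3/2}=\tfrac23\zeta^{3/2}+s_n\zeta^{1/2}+\tfrac14s_n^2\zeta^{-1/2}+O(\zeta^{-3/2}).
\]
Also $\M\sigma_3\M^{-1}=\left(\begin{smallmatrix}0&-i\\ i&0\end{smallmatrix}\right)$. By condition (c) of the RH problem for $\Psi$ and by \eqref{hdef}, on the boundary of the disc
\[
P^{(1)}(P^{(\infty)})^{-1}=I+n^{-1/3}\,\mathsf E\begin{pmatrix}0&ih(s)/\hat f\\ is^2/4&0\end{pmatrix}\mathsf E^{-1}+O(n^{-2/3}).
\]
The remaining jumps are exponentially close to $I$. By the small norm theorem, outside the discs $S(P^{(\infty)})^{-1}-I$ equals the principal part at $x$ of the $n^{-1/3}$ term, up to $O(n^{-2/3})$.

Since $\varpi^{1/2}/D=1+O((z-x)^{1/2})$, the first column of $\mathsf E(x)$ is $(f'(x)(x+1))^{1/4}$ times that of $D(\infty)^{\sigma_3}\M^{-1}$. As $\det\mathsf E=1$, this column determines $\mathsf E(x)\sigma_+\mathsf E(x)^{-1}$. Both $f'(x)$ and $x+1$ are $2+O(n^{-2/3})$. Hence, outside the lenses and the discs,
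\[
S=D(\infty)^{\sigma_3}\M^{-1}\Big(I+\frac{ih(s)\,\sigma_+}{n^{1/3}(z-x)}+O(n^{-2/3})\Big)\beta^{-\sigma_3}\M D^{-\sigma_3}.
\]
We have $(\M^{-1}\sigma_3\M)_{11}=0$ and $(\M^{-1}\sigma_+\M)_{11}=i/2$. So on a fixed contour around $[-1,1]$, inside which $g$ is analytic,
\begin{equation}\label{Wedge}
W(z)=2nJ(z)-\frac{D'(z)}{D(z)}+\frac{h(s)}{2n^{1/3}(z-1)R(z)}+O(n^{-2/3}).
\end{equation}
Within this error we may set $x=1$ in $D$. Then
\[
D(z)=((z-1)(z-y))^{1/2}J(z)\exp\Big(\frac\tau2\sum_{k\ge0}g_kJ(z)^k\Big).
\]

{\bf Step 3: Linear statistics.}
The mean density outside the contour is exponentially small and has Gaussian decay. So we obtain means of linear statistics by integrating \eqref{Wedge} over the contour. For the test function $g$ this gives
\[
\E\,\nu_n(g)=\omega(g)-\tfrac12(g(1)+g(y))+\tau\sigma^2(g)+O(n^{-1/3}).
\]
The left-hand side is $\frac{d}{d\tau}\log\E_{x,y}e^{\tau\nu_n(g)}$. Integrating in $\tau$ proves \eqref{CLT}.

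For $\tau=0$ and the test function $\lambda(\lambda-y)$ we get
\[
\E_{x,y}\sum_j\lambda_j(\lambda_j-y)=\frac n4+\frac y2+\frac{(1-y)h(s)}{2n^{1/3}}+O(n^{-2/3}).
\]
A dilation of all variables about $y$ in the integral \eqref{Zdef} gives the exact identity
\[
(x-y)\,\partial_x\log Z_n(x,y)=n^2+2n-2nx(x-y)-4n\,\E_{x,y}\sum_j\lambda_j(\lambda_j-y).
\]
The right-hand side is $-2n^{2/3}(1-y)h(s)+O(n^{1/3})$, which proves \eqref{logder}. The same identity with $x$ and $y$ exchanged shows that $\partial_y\log Z_n(x,y)=O(n)$.

{\bf Step 4: The lower bound.}
Write $x_1=x$ and $x_2=y$. For real $x_1',x_2'$, Jensen's inequality gives
\[
\log\frac{Z_n(x_1',x_2')}{Z_n(z_1,z_2)}\ge\sum_{l=1}^2\Big(-n(x_l'^2-x_l^2)+\E_{z_1,z_2}\sum_j\log\frac{|x_l'-\lambda_j|}{|z_l-\lambda_j|}\Big).
\]
Average over $|x_l'-x_l|\le\eta_l$. The first term becomes $-n\eta_l^2/3$. The average of the logarithm is at least $-C\eta_l^2/|z_l-\lambda_j|^2$. By Proposition \ref{loop}(a),
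\[
\E_{z_1,z_2}\sum_j\frac{\eta_l^2}{|z_l-\lambda_j|^2}\le C+2n\eta_l|\Im J(z_l)|\le C .
\]
So $Z_n(x_1',x_2')\ge cZ_n(z_1,z_2)$ for some such $x_1',x_2'$. Since $\eta_1=O(n^{-2/3})$ and $\eta_2=O(1/n)$, the derivative bounds of Step 3 give $Z_n(x,y)\ge cZ_n(x_1',x_2')$. The order $n^{5/12}$ now follows from Proposition \ref{loop}(b).
\end{proof}

\subsection{From the Gaussian ensemble to the trap}

Let $\widetilde\gamma_N$ be defined by \eqref{gammadef} with $\widetilde\Phi_N$ in place of $\Phi_N$. Put
\[
n=N-1,\qquad r=\sqrt{n/N},\qquad \hat x=\Lambda(x)/r,\qquad \hat y=\Lambda(y)/r,
\]
and define the continuous positive function
\[
\mathcal J(x,y)=\frac1\pi\big(\Lambda'(x)\xi'(x)\Lambda'(y)\xi'(y)\big)^{1/4}\left(\frac{\Lambda(x)-\Lambda(y)}{\xi(x)-\xi(y)}\right)^{1/2}.
\]

\begin{lemma}\label{transfer}
\begin{enumerate}
\item[\rm (a)] Let $K>0$. For large $N$ and $|x|,|y|\le1+KN^{-2/3}$,
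\[
\widetilde\gamma_N(x,y)\le\frac{C\sqrt N}{(|x-y|+1/N)^{1/2}},\qquad |\gamma_N(x,y)-\widetilde\gamma_N(x,y)|\le CN^{1/4}.
\]
\item[\rm (b)] If $(\hat x,\hat y)$ satisfies the assumptions of Proposition \ref{bulk} or of Proposition \ref{edge}, then
\[
\gamma_N(x,y)=\mathcal J(x,y)\,Z_n(\hat x,\hat y)\,(1+o(1)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Insert \eqref{trial2} into \eqref{gammadef}, and write the images under $\Lambda$ of the $n$ integration variables as $r\lambda_j$. The two factors contain $\LL(\nu+\nu')/2$ and $\LL(\nu-\nu')/2$, where
\[
\nu=\sum_{j=1}^n\delta_{r\lambda_j}+\tfrac12(\delta_{\Lambda(x)}+\delta_{\Lambda(y)})-N\rho_0,\qquad
\nu'=\tfrac12(\delta_{\Lambda(x)}-\delta_{\Lambda(y)}).
\]
Their sum is $\LL(\nu)+\LL(\nu')$, and $(\Lambda'(x)\Lambda'(y))^{1/2}e^{\LL(\nu')}=\pi\mathcal J(x,y)$. The monic orthogonal polynomial of degree $n$ for $e^{-2N\lambda^2}$ has squared norm $\sqrt{\pi/(2N)}\,n!\,(4N)^{-n}$. We obtain the exact formula
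\begin{equation}\label{exact}
\widetilde\gamma_N(x,y)=\frac{\sqrt{2\pi N}\,(n/e)^n}{n!}\,\mathcal J(x,y)\,Z_n(\hat x,\hat y)\,
\frac{\E_{\hat x,\hat y}\,e^{\LL(\nu)}}{\E_G\,e^{\LL(\nu_N)}} .
\end{equation}
The denominator refers to the Gaussian ensemble of $N$ points. It is bounded below by Lemma \ref{tilting}(a). The first factor tends to $1$.

For a smooth function $g$ on the circle put $g_r(\lambda)=g(r\lambda)$. Then
\begin{equation}\label{nurel}
\nu(g)=\nu_n(g_r)+\tfrac12(g_r(\hat x)+g_r(\hat y))-\int(Ng-ng_r)\rho_0 .
\end{equation}
The last integral is $O(\|g\|_{C^1})$, and it converges to $\int(g+\frac12\lambda g')\rho_0=\omega(g)$. In particular, $\|\E\nu\|$ is bounded whenever $\|\E\nu_n\|$ is.

(a) Let $z_1,z_2$ be attached to $\hat x,\hat y$ as in Proposition \ref{loop}. Comparing the integrands pointwise, and using Proposition \ref{loop}(a) and Lemma \ref{tilting}(a), we find
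\[
Z_n(\hat x,\hat y)\,\E_{\hat x,\hat y}\,e^{\LL(\nu)}\le Z_n(z_1,z_2)\,\E_{z_1,z_2}\,e^{\LL(\nu)}\le CZ_n(z_1,z_2).
\]
The first bound now follows from Proposition \ref{loop}(b), since $\eta_l\ge c/n$. In particular $\widetilde\gamma_N(x,x)\le CN$. We have $\big||\Phi_N|-|\widetilde\Phi_N|\big|\le|\delta|$. So Corollary \ref{pointwise} and the Cauchy-Schwarz inequality give
\[
|\gamma_N(x,y)-\widetilde\gamma_N(x,y)|\le CN^{-1/4}\big(\widetilde\gamma_N(x,x)^{1/2}+\widetilde\gamma_N(y,y)^{1/2}\big)+CN^{-1/2}\le CN^{1/4}.
\]

(b) In both cases $Z_n(\hat x,\hat y)\ge cZ_n(z_1,z_2)$. In the bulk this follows from \eqref{Kras} and Proposition \ref{loop}(b), and at the edge it is part of Proposition \ref{edge}. So $\PP_{\hat x,\hat y}$ has a bounded density with respect to $\PP_{z_1,z_2}$. By Proposition \ref{loop}(a) and Lemma \ref{concentration}(b), $\E_{\hat x,\hat y}\|\nu_n\|$ is then bounded.

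Since $g_r\to g$ in $H^3$, it follows from \eqref{nurel} and \eqref{CLT} that $\nu(g)$ converges in law to $\mathcal N(0,\sigma^2(g))$. This is also the limit law of $\nu_N(g)$ under $\PP_G$. By Lemma \ref{tilting}(b), the quotient of expectations in \eqref{exact} tends to $1$. Finally, $Z_n(\hat x,\hat y)\ge cN^{5/12}$ in both cases, so the error $O(N^{1/4})$ in (a) is negligible.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{theorem1}]
For large $N$ the upper bound follows from Lemma \ref{transfer}(a). It then holds for all $N$, since each $\gamma_N$ is bounded. Let $x=x_N$ and $y=y_N$ converge to distinct points of $(-1,1)$. By Lemma \ref{transfer}(b) and \eqref{Kras},
\[
\frac{\gamma_N(x,y)}{\sqrt N}=\frac{G(3/2)^4}{\pi\,|\xi(x)-\xi(y)|^{1/2}}
\prod_{x'\in\{x,y\}}\Big(\Lambda'(x')\,\xi'(x')\sqrt{1-\Lambda(x')^2}\Big)^{1/4}+o(1).
\]
By \eqref{derivs}, $\Lambda'\xi'\sqrt{1-\Lambda^2}=\pi\sin\theta/(2T)$. So the main term is $\Gamma(x,y)$. As the sequences were arbitrary, the convergence is locally uniform.
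\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}]
On $[-1,1]^2$, both $N^{-1/2}\gamma_N$ and $\Gamma$ are bounded by $C|x-y|^{-1/2}$. By Schur's test, their parts with $|x-y|<\varepsilon$ have operator norm at most $C\sqrt\varepsilon$. The remaining parts converge in Hilbert-Schmidt norm, by Theorem \ref{theorem1} and dominated convergence. This proves that $\Gamma$ is compact, and it gives norm convergence on $L^2(-1,1)$.

Let $\mathsf n$ be the number of particles outside $[-1,1]$. It is well known that $\E_G\mathsf n=O(1)$. Hadamard's inequality then gives $\PP_G(\mathsf n\ge k)\le C^k/k!$. By Lemma \ref{tilting}(a), $\mathsf n$ has bounded mean under $\widetilde\Phi_N^2$. By Theorem \ref{theorem3} and $\mathsf n\le N$, it also has bounded mean under $\Phi_N^2$. This mean is the trace of the compression of $\gamma_N$ to $\R\setminus[-1,1]$. Since $\gamma_N$ is a positive operator, its off-diagonal blocks have norm $O(N^{1/4})$. Hence $N^{-1/2}\gamma_N\to\Gamma$ in norm on $L^2(\R)$.

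The eigenvalues converge by the min-max principle. In the variable $\xi$, the kernel $\Gamma$ is $|\xi-\xi'|^{-1/2}$ multiplied on both sides by a positive function. The Fourier transform of $|\xi|^{-1/2}$ is positive. So $\Gamma$ is strictly positive definite on $L^2(-1,1)$, and $e_j(\Gamma)>0$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem4}]
The second identity in \eqref{derivs} gives $\Lambda'(1)=V'(1)^{1/3}/2$. So for $x=1+sV'(1)^{-1/3}N^{-2/3}$ we have
\[
\hat x=1+\frac{s+O(N^{-1/3})}{2n^{2/3}} .
\]
Also $\mathcal J(x,y)\to\mathcal J(1,y)>0$. Both statements now follow from Lemma \ref{transfer}(b) and Proposition \ref{edge}, after integrating \eqref{logder}.
\end{proof}

\section{Concluding remarks}\label{section4}

\subsection{The harmonic trap}

For $V(x)=4x^2$ we have $T=\pi/2$ and $\xi(x)=x$, so that
\[
\Gamma(x,y)=\frac{G(3/2)^4}\pi\,\frac{((1-x^2)(1-y^2))^{1/8}}{|x-y|^{1/2}} .
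\]
Theorem \ref{theorem2} therefore confirms the prediction of \cite{FFGW}. The numerical value found there is $e_1(\gamma_N)\approx1.43\sqrt N$.

\subsection{Short distances}

For any regular trap, as $y\to x\in(a,b)$,
\[
\sqrt N\,\Gamma(x,y)\sim\frac{G(3/2)^4}{\sqrt{2\pi}}\left(\frac{N\rho(x)}{|x-y|}\right)^{1/2}.
\]
This is the large distance behavior of the homogeneous gas of density $N\rho(x)$. At macroscopic distances, \eqref{Gamma} depends on the whole trap through $\theta$ and $T$.

\subsection{What remains open}

Theorem \ref{theorem4} gives the order and the shape of $\gamma_N$ at the edge, but we have not determined the limit of $N^{-5/12}\gamma_N(b,y)$. Our proofs also use that the zero energy curve is a single regular orbit. They do not cover a gas that occupies several intervals, or a trap with a critical point at the Fermi energy.

\end{document}
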